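\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RP}{\mathbb{R}\mathrm{P}}
\newcommand{\CP}{\mathbb{C}\mathrm{P}}
\newcommand{\Vol}{\mathrm{Vol}}

\begin{document}
\title{The number of non-spherical components of a real algebraic surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The inequality of Arnold and Kharlamov bounds the number of orientable components of positive genus of a real algebraic surface in terms of its geometric genus $p_g$. We prove that it is asymptotically sharp. In every degree $d$ we construct a nonsingular surface in $\RP^3$ with at least $(d-8)^3/6$ tori among its components, so the largest possible number of non-spherical components is
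$$\frac{d^3}{6}+O(d^2).$$
The same surface has at least as many spheres, and is therefore asymptotically extremal for the Smith--Thom inequality as well. We also prove asymptotic sharpness for surfaces in any real projective threefold with a real point, and for complete intersections of any codimension.
\end{abstract}
\maketitle

\section{Introduction}

The first part of Hilbert's sixteenth problem concerns the shapes that a nonsingular real curve or surface of given degree can take. For surfaces in $\RP^3$ the list of shapes is known up to degree four. In higher degree we have a few general inequalities instead, and a basic question about each of them is whether it can be improved.

Plane curves show what to expect. Harnack \cite{Harnack} bounded the number of components of a curve and constructed curves attaining the bound. Petrovskii bounded the difference between the numbers of even and odd ovals. Arnold \cite{Arnold} found a restriction of a different kind: on a curve of degree $2k$, at most $\binom{k-1}{2}+1$ ovals of a given parity can contain other ovals. It is easy to come within one of Arnold's bound, by replacing every oval of a Harnack curve of degree $k$ with two parallel copies.

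Each of the three restrictions has a version for surfaces (see \cite{DK,Kharlamov}, and \cite{Finashin} for the third). Let $X\subset\CP^3$ be a nonsingular real surface of degree $d$, with real part $\RR X$. Write $b_*$ for the total Betti number modulo $2$, and set
$$\nu(X)=\text{number of orientable components of $\RR X$ of positive genus}.$$
Then:
\begin{align}
b_*(\RR X)&\leq d^3-4d^2+6d &&\text{(Smith--Thom)},\label{smith}\\
|\chi(\RR X)-1|&\leq h^{1,1}(X)-1&&\text{(Comessatti--Petrovskii--Oleinik)},\label{cpo}\\
\nu(X)&\leq p_g(X)+1=\tbinom{d-1}{3}+1&&\text{(Arnold--Kharlamov)}.\label{arnold}
\end{align}
The third inequality says something that the first two do not. Tori are invisible to \eqref{cpo}, and \eqref{smith} leaves room for about $d^3/4$ of them, whereas \eqref{arnold} allows only about $d^3/6$.

\begin{remark}
A nonorientable closed surface in $\RP^3$ is one-sided, hence nonzero in $H_2(\RP^3;\ZZ/2)$, and any two such surfaces meet. So $\RR X$ has at most one nonorientable component, and at most $\nu(X)+1$ of its components are not spheres.
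\end{remark}

Viro \cite{ViroM} showed that \eqref{smith} and \eqref{cpo} are attained in every degree. For \eqref{arnold} we know of no previous answer to the question of sharpness, even to leading order. The order of growth $d^3$ is known to be correct. Gayet and Welschinger \cite{GW} proved that random hypersurfaces contain many copies of any prescribed component, and Ancona \cite{Ancona} constructed hypersurfaces with a number of such copies of the maximal order; these methods do not aim at the optimal constant. In the surfaces that Bihan \cite{Bihan1,Bihan2} built to have many components, products of curves contribute about $d^3/12$ tori. A thin tube around a space curve with many ovals gives about $d^3/8$, as we recall in Section~\ref{sec:toy}.

Our first result closes the gap between these constructions and \eqref{arnold}.

\begin{thm}\label{thm:main}
For every $d\geq1$ there is a nonsingular real surface $X\subset\CP^3$ of degree $d$ such that at least $(d-8)^3/6$ components of $\RR X$ are tori and at least $(d-8)^3/6$ are spheres. In particular, the largest number of non-spherical components of a nonsingular real surface of degree $d$ is
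$$\frac{d^3}{6}+O(d^2).$$
\end{thm}

These tori and spheres contribute at least $(d-8)^3$ to $b_*(\RR X)$. Thus one family of surfaces is asymptotically extremal for both \eqref{smith} and \eqref{arnold}, and all its remaining components together have total Betti number $O(d^2)$.

Inequality \eqref{arnold} holds for any nonsingular real projective surface, with a correction that involves only the first Betti number of $X$ (see the Appendix). It turns out to be asymptotically sharp well beyond projective space.

\begin{thm}\label{thm:threefold}
Let $W$ be a nonsingular, geometrically irreducible, real projective threefold with a real point, and let $L$ be an ample real line bundle on $W$. Let $\nu_d$ be the maximum of $\nu(X)$ over nonsingular real surfaces $X\in|dL|$. Then
$$\lim_{d\to\infty}\frac{\nu_d}{d^3}=\frac{L^3}{6},$$
and the limit is the same if only tori are counted.
\end{thm}

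\begin{thm}\label{thm:ci}
For every $r\geq1$ there is a constant $C_r$ with the following property. For all positive integers $d_1,\dots,d_r$ there is a nonsingular real complete intersection $X\subset\CP^{r+2}$ of multidegree $(d_1,\dots,d_r)$ such that the number of tori among the components of $\RR X$ is at least
$$\Big(1-\frac{C_r}{\max_i d_i}\Big)\,p_g(X).$$
\end{thm}

Complete intersections are simply connected, so the upper bound in Theorem~\ref{thm:ci} is again $p_g(X)+1$.

The proof of Theorem~\ref{thm:main} is a recursion from degree $k-1$ to degree $2k$. It uses small perturbations of a doubled surface, which go back to Viro \cite{ViroMulti}. Its skeleton is that of Bihan \cite{Bihan1,Bihan2}: the new surface contains two copies of an old one, several copies of a double plane, and a product of two curves. What we add is the choice of the branch surface. We take it to be nearly a square as well, multiplied by a linear function. Where this function is positive the surface becomes a tube around a space curve, and where it is negative the old components survive in two copies. With this choice essentially all of $p_g$ is realized by tori. The construction is explicit enough to be checked with the implicit function theorem alone.

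For Theorem~\ref{thm:threefold} we pack many copies of the surface of Theorem~\ref{thm:main} into a small neighbourhood of one real point of $W$. This combines a simple case of Viro's patchworking \cite{ViroGluing} with the rescaling of sections governed by the Okounkov body, which was used by Witt Nystr\"om \cite{WN} and Kaveh \cite{Kaveh} to construct K\"ahler and symplectic embeddings. Theorem~\ref{thm:ci} uses a simple case of patchworking for complete intersections \cite{Sturmfels,Bihan3}. We prove both patchworking statements directly.

\subsection{What remains open}
Our results concern the leading term. We do not know for which $d$ the bound \eqref{arnold} is attained exactly. The components we construct have genus at most one, and we do not know whether $(1/6-o(1))d^3$ components of genus at least two are possible. Nor do we improve the bounds on the total number of components, whose maximum is asymptotic to $\zeta d^3$ with $3/8\leq\zeta\leq5/12$ by Bihan \cite{Bihan2} and Brugall\'e \cite{Brugalle}. For the related problem of maximizing the number of nonempty ovals of a plane curve, with both parities counted, see Orevkov \cite{Orevkov}.

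\subsection{Plan of the paper}
Section~\ref{sec:toy} sets up the tools and uses them on two simple examples. Theorems~\ref{thm:main}, \ref{thm:threefold} and \ref{thm:ci} are proved in Sections~\ref{sec:main}, \ref{sec:threefold} and \ref{sec:ci}. The lemmas are proved in Section~\ref{sec:lemmas}, and Section~\ref{sec:examples} gives some examples. The Appendix contains a proof of the Arnold--Kharlamov inequality in the form that we need.

\section{A toy model: doubling and tubes}\label{sec:toy}

Let $\Phi$ be a smooth map from a manifold to $\RR^c$. A \emph{regular component} of $\Phi$ is a compact connected component of $\Phi^{-1}(0)$ along which $d\Phi$ is surjective. A \emph{regular torus}, \emph{sphere} or \emph{oval} is a regular component diffeomorphic to $S^1\times S^1$, $S^2$ or $S^1$. Regular components are unaffected by a change of coordinates, or by multiplying a coordinate of $\Phi$ by a nowhere vanishing function.

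We use three elementary lemmas, whose proofs are in Section~\ref{sec:lemmas}.

\begin{lemma}[Persistence]\label{lem:persist}
Let $\Sigma_1,\dots,\Sigma_q$ be distinct regular components of $\Phi$. If $\widetilde\Phi$ is sufficiently $C^1$-close to $\Phi$ on a compact neighbourhood of their union, then $\widetilde\Phi$ has distinct regular components diffeomorphic to $\Sigma_1,\dots,\Sigma_q$, lying in any prescribed neighbourhoods of them.
\end{lemma}

One consequence will be used at the end of each proof. Suppose that we have found real equations of the required degrees with some regular components. Then we may perturb the coefficients so that the equations define a nonsingular complex variety. Indeed, by Bertini's theorem the singular members form a proper Zariski closed set, and its complement is dense in the space of real equations. The regular components persist, and they are components of the real part of the perturbed variety.

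\begin{lemma}[Elimination]\label{lem:elim}
Let $R:\RR^n\to\RR^c$ (with $c\geq0$), $A:\RR^n\to\RR$ and $B:\RR^n\times\RR\to\RR$ be smooth. Let $\Sigma_1,\dots,\Sigma_q$ be distinct regular components of
$$(p,v)\mapsto\big(R(p),\,A(p),\,B(p,v)\big).$$
Then for all small $\varepsilon>0$ the map
$$p\mapsto\big(R(p),\,B(p,A(p)/\varepsilon)\big)$$
has distinct regular components diffeomorphic to $\Sigma_1,\dots,\Sigma_q$, lying in any prescribed neighbourhoods of their projections to $\RR^n$.
\end{lemma}

Put $h(m)=(m-1)(m-2)/2$.

\begin{lemma}[Harnack curves]\label{lem:harnack}
For every $m\geq1$ there are real polynomials $A_m(y,z)$ and $B_m(x,y)$ of degree $m$, each with $h(m)$ regular ovals, such that:
\begin{itemize}
\item[1)] $A_m(0,z)$ has $m$ simple real roots, and these ovals of $A_m$ avoid the line $y=0$;
\item[2)] the homogeneous part of degree $m$ of $B_m$ is $\prod_{i=1}^m(x-\lambda_iy)$, with distinct real $\lambda_i$.
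\end{itemize}
\end{lemma}

\subsection{Doubling a curve}
The map $(A_k,\,v^2-1)$ has two regular components over each oval of $A_k$. By Lemma~\ref{lem:elim}, the polynomial $A_k^2/\varepsilon^2-1$ of degree $2k$ has two ovals near each of them, and they bound an annulus. This is the construction that comes within one of Arnold's bound for curves.

\subsection{A tube around a space curve}
Let $F$ and $H$ be polynomials of degree $k$ on $\RR^3$. Over each regular oval of $(F,H)$, the map $(F,\,H,\,u^2+v^2-1)$ has a regular torus. Eliminating $v$ and then $u$, we find as many tori on the surface
\begin{equation}\label{tube}
F^2/\delta^2+H^2/\varepsilon^2=1
\end{equation}
of degree $d=2k$. The curve $F=H=0$ has genus $g_k=k^2(k-2)+1$, so at best this gives about $k^3=d^3/8$ tori.

The identity
$$\binom{2k-1}{3}=g_k+2\binom{k-1}{3}$$
shows what is missing: the geometric genus of two surfaces of degree $k$. In \eqref{tube} these are the complex conjugate surfaces $F/\delta=\pm iH/\varepsilon$, which have no two-dimensional real part. If the sign in front of $H^2$ were negative they would be real, but there would be no tube. We will arrange for both signs to occur, in different regions of space.

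\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

For $k\geq2$ set
$$a_k=(k-1)h(k)+k\,h(k-1)=\tfrac12(k-2)(2k^2-5k+1).$$

\begin{prop}\label{prop:step}
Let $k\geq2$. Suppose that a real polynomial $P$ on $\RR^3$ of degree at most $k-1$ has $t$ regular tori and $s$ regular spheres. Then some real polynomial of degree at most $2k$ has $2t+a_k$ regular tori and $2s+k(k-1)^2$ regular spheres.
\end{prop}

\begin{proof}
The polynomial will be
\begin{equation}\label{final}
f=\frac{F^2}{\delta^2}+\ell\,\frac{H^2}{\varepsilon^2}-G,
\end{equation}
where $F$, $H$, $\ell$, $G$ have degrees at most $k$, $k-1$, $1$, $2k$. There are four small parameters $\sigma,\tau,\varepsilon,\delta$, which are fixed in this order.

\medskip
\emph{Step 1: the polynomial $G$.} Write $A=A_k$ and $B=B_{k-1}$, and let
$$B^\infty(x,y)=\prod_{i=1}^{k-1}(x-\lambda_iy)$$
be the top homogeneous part of $B$. Choose $y_*>0$ so small that the $h(k)$ ovals of $A$ avoid the strip $|y|\leq y_*$, and that for $|y|\leq y_*$ the polynomial $A(y,\cdot)$ has $k$ simple real roots $\zeta_1(y),\dots,\zeta_k(y)$. Pick $0<y_1<\dots<y_{2k}<y_*$ and put
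$$G(y)=\prod_{j=1}^{2k}(y-y_j).$$
Then $G$ is positive for $y<y_1$, for $y>y_{2k}$, and on the $k-1$ intervals $(y_{2j},y_{2j+1})$ with $1\leq j\leq k-1$.

\medskip
\emph{Step 2: the polynomial $H$.} For $\sigma>0$ let $H_\sigma(x,y)=\sigma^{k-1}B(x/\sigma,y/\sigma)$, and consider the map $\Psi_\sigma:\RR^5\to\RR^3$ given by
$$\Psi_\sigma(x,y,z,u,v)=\big(A(y,z),\ H_\sigma(x,y),\ u^2+v^2-G(y)\big).$$
We look at it on two scales.

As $\sigma\to0$, the map $\Psi_\sigma$ converges in $C^1$ on compact sets to
$$\big(A(y,z),\ B^\infty(x,y),\ u^2+v^2-G(y)\big).$$
For $y\neq0$ the equation $B^\infty=0$ defines $k-1$ disjoint planes $x=\lambda_iy$, along which $\partial_xB^\infty\neq0$. For each $i$ and each oval $O$ of $A$ we have $G>0$ on $O$, so the set
$$\{x=\lambda_iy,\quad (y,z)\in O,\quad u^2+v^2=G(y)\}$$
is a regular torus of the limit map. This gives $(k-1)h(k)$ tori. Also, for $1\leq i,j\leq k-1$ and $1\leq l\leq k$, the set
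$$\{x=\lambda_iy,\quad z=\zeta_l(y),\quad y_{2j}\leq y\leq y_{2j+1},\quad u^2+v^2=G(y)\}$$
is a regular sphere, because $G$ has simple zeros at the ends of the interval and is negative just outside it. This gives $k(k-1)^2$ spheres. On all these components $|y|\geq y_1$.

Next substitute $(x,y)=(\sigma x',\sigma y')$ and divide the second coordinate of $\Psi_\sigma$ by $\sigma^{k-1}$. The limit is now
$$\big(A(0,z),\ B(x',y'),\ u^2+v^2-G(0)\big).$$
Since $G(0)>0$, it has a regular torus for each root of $A(0,z)$ and each oval of $B$. This gives $k\,h(k-1)$ tori. In the original coordinates they lie in a region where $y=O(\sigma)$, so they are different from the previous components.

By Lemma~\ref{lem:persist} we can fix $\sigma$ so that $\Psi_\sigma$ has $a_k$ regular tori and $k(k-1)^2$ regular spheres. We write $H=H_\sigma$.

\medskip
\emph{Step 3: the polynomials $F$ and $\ell$.} After a translation we may assume that the $t+s$ given components of $P$ lie in $\{x>0,\ y<0\}$. For $\tau>0$ put
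$$F_\tau=A(y,z)+\tau\,x\,P(\tau^2x,y,z),\qquad \ell_\tau=1-\tau x.$$
As $\tau\to0$ we have $F_\tau\to A$ and $\ell_\tau\to1$, in $C^1$ on compact sets. Hence for small $\tau$ the map
\begin{equation}\label{psi}
\big(F_\tau,\ H,\ u^2+\ell_\tau v^2-G\big)
\end{equation}
still has $a_k$ regular tori and $k(k-1)^2$ regular spheres, and $\ell_\tau>0$ on all of them.

In the coordinate $\xi=\tau^2x$ we have instead
$$\tau F_\tau=\xi\,P(\xi,y,z)+\tau A(y,z)\longrightarrow\xi\,P(\xi,y,z).$$
So for small $\tau$ the polynomial $F_\tau$ has $t$ regular tori and $s$ regular spheres on which $y<0$ and $\xi\geq\xi_0$, for some $\xi_0>0$ independent of $\tau$. Call them the \emph{old components}. On them $G>0$, and $\ell_\tau=1-\xi/\tau<0$ once $\tau<\xi_0$. We fix such a $\tau$ and write $F=F_\tau$ and $\ell=\ell_\tau$.

\medskip
\emph{Step 4: elimination.} Apply Lemma~\ref{lem:elim} to \eqref{psi}, replacing $v$ by $H/\varepsilon$. We fix $\varepsilon$ so that the map
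\begin{equation}\label{FQ}
(F,\ u^2+Q):\RR^4\to\RR^2,\qquad Q=\ell\,H^2/\varepsilon^2-G,
\end{equation}
has $a_k$ regular tori and $k(k-1)^2$ regular spheres in the region $\ell>0$.

On each old component we have $\ell<0$ and $G>0$, and therefore $Q<0$. Over it the map \eqref{FQ} has two further regular components, the graphs $u=\pm\sqrt{-Q}$, and they lie in the region $\ell<0$. Altogether \eqref{FQ} has $2t+a_k$ regular tori and $2s+k(k-1)^2$ regular spheres.

Now apply Lemma~\ref{lem:elim} once more, replacing $u$ by $F/\delta$. For small $\delta$ the polynomial $F^2/\delta^2+Q$, which is \eqref{final}, has the required components.
\end{proof}

Let $m(d)\geq0$ be the largest integer $m$ such that some real polynomial of degree at most $d$ on $\RR^3$ has at least $m$ regular tori and at least $m$ regular spheres. It is finite by \eqref{smith}, and it is nondecreasing in $d$. For $k\geq2$ we have $k(k-1)^2-a_k=(5k^2-9k+2)/2>0$. Proposition~\ref{prop:step} therefore gives
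\begin{equation}\label{rec}
m(2k)\geq2\,m(k-1)+a_k.
\end{equation}
We prove by induction that
\begin{equation}\label{md}
m(d)\geq\frac{(d-8)^3}{6}\qquad\text{for all }d\geq0.
\end{equation}
There is nothing to prove for $d\leq8$, and $m(9)\geq a_4=13$. If $d\geq10$, put $k=\lfloor d/2\rfloor\geq5$. Then
\begin{align*}
6\,m(d)&\geq2(k-9)^3+6a_k\\
&=(2k-7)^3+3k^2+225k-1121\\
&\geq(2k-7)^3\geq(d-8)^3.
\end{align*}
This proves \eqref{md}. A small perturbation of the polynomial defines a nonsingular surface of degree exactly $d$, which proves the first statement of Theorem~\ref{thm:main}. The second follows from the first, from \eqref{arnold}, and from the remark after \eqref{arnold}.\qed

\section{Proof of Theorem \ref{thm:threefold}}\label{sec:threefold}

We start with the upper bound. Let $X\in|dL|$ be nonsingular. By the Lefschetz hyperplane theorem, $X$ is connected and $b_1(X;\ZZ/2)=b_1(W;\ZZ/2)$. The exact sequence $0\to K_W\to K_W(X)\to K_X\to0$ gives
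$$p_g(X)\leq h^0(W,K_W+dL)+h^1(W,K_W)=\frac{L^3}{6}\,d^3+O(d^2).$$
By Proposition~\ref{prop:arnold} in the Appendix, $\nu_d\leq L^3d^3/6+O(d^2)$.

For the lower bound, fix a real point $o$ of $W$. Choose real regular functions $x_1,x_2,x_3$ that form local coordinates centred at $o$, and a real local trivialization of $L$. A real section of $L^d$ is then a convergent power series in $x$ with real coefficients. Let $\Gamma_d\subset\NN^3$ be the set of lexicographically smallest exponents of the nonzero real sections of $L^d$. The \emph{Okounkov body} $\Delta$ is the closure of $\bigcup_d\Gamma_d/d$.

\begin{lemma}\label{lem:okounkov}
The set $\Delta$ is a convex body of volume $L^3/6$. If $K$ is a convex polytope in the interior of $\Delta$, then $dK\cap\ZZ^3\subset\Gamma_d$ for all large $d$.
\end{lemma}

\begin{lemma}\label{lem:transplant}
Let $P$ be a real polynomial all of whose exponents lie in $\Gamma_d$. If $P$ has $q$ regular tori in $\RR^3$, then some real section of $L^d$ has $q$ regular tori in $\RR W$.
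\end{lemma}

Both lemmas are proved in Section~\ref{sec:lemmas}. It remains to find a polynomial with exponents in $dK$ and many tori.

Fix an integer $n\geq13$. The planes $\alpha_i\in n\ZZ$ and $\alpha_i-\alpha_j\in n\ZZ$ cut $\RR^3$ into simplices, which we call \emph{cells}. Each cell has volume $n^3/6$, and is the image of
$$T_n=\{\alpha\in\RR^3:\ \alpha_i\geq0,\ \alpha_1+\alpha_2+\alpha_3\leq n\}$$
under an affine automorphism of $\ZZ^3$.

By \eqref{md} and a translation, there is a polynomial of degree at most $n-4$ with at least $(n-12)^3/6$ regular tori in the open positive octant. After multiplication by $x_1x_2x_3$, its exponents lie in the interior of $T_n$. An affine automorphism of $\ZZ^3$ acts on Laurent polynomials by a monomial change of coordinates, which is a diffeomorphism of the positive octant, followed by multiplication by a monomial. So for every cell $C$ there is a Laurent polynomial
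$$P_C=\sum_\alpha p_{C,\alpha}x^\alpha,$$
with exponents in the interior of $C$, which has at least $(n-12)^3/6$ regular tori in the positive octant.

Let $\varphi:\RR\to\RR$ be the convex function that is affine on each interval $[jn,(j+1)n]$ and satisfies $\varphi(jn)=nj^2$ for $j\in\ZZ$. Put
$$\omega(\alpha)=\sum_i\varphi(\alpha_i)+\sum_{i<j}\varphi(\alpha_i-\alpha_j).$$
On a cell $C$, each of the six terms agrees with an affine function. The term exceeds that function exactly outside a closed slab, and $C$ is the intersection of the six slabs. Thus there is an affine function $\omega_C(\alpha)=\langle w_C,\alpha\rangle+c_C$ such that $\omega=\omega_C$ on $C$ and $\omega>\omega_C$ outside $C$. If $C'\neq C$, then $\omega_C-\omega_{C'}$ takes both signs, so $w_C\neq w_{C'}$.

Fix $K$ as in Lemma~\ref{lem:okounkov} and a large $d$. For $\tau>0$ define
$$P_\tau(x)=\sum_{C\subset dK}\ \sum_\alpha p_{C,\alpha}\,\tau^{\omega(\alpha)}x^\alpha.$$
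Write $\tau^wx=(\tau^{w_1}x_1,\tau^{w_2}x_2,\tau^{w_3}x_3)$. For each cell $C\subset dK$ we have
$$\tau^{-c_C}P_\tau(\tau^{-w_C}x)=\sum_{C'\subset dK}\ \sum_\alpha p_{C',\alpha}\,\tau^{\omega(\alpha)-\omega_C(\alpha)}x^\alpha\longrightarrow P_C(x)\qquad(\tau\to0).$$
By Lemma~\ref{lem:persist}, the tori of $P_C$ give regular tori of $P_\tau$ on which $\log x=-w_C\log\tau+O(1)$. The vectors $w_C$ are distinct, so for small $\tau$ different cells give different tori.

The polytope $dK$ contains $6\Vol(K)d^3/n^3-O(d^2)$ cells, where the implied constant depends on $K$ and $n$. By Lemmas~\ref{lem:okounkov} and \ref{lem:transplant}, some real section of $L^d$ has at least
$$\Vol(K)\,\frac{(n-12)^3}{n^3}\,d^3-O(d^2)$$
regular tori. For large $d$ the bundle $L^d$ is very ample, so we may perturb the section to make its divisor nonsingular. Now let $d\to\infty$, then let $n\to\infty$, and let $K$ exhaust the interior of $\Delta$. This gives the lower bound $\Vol(\Delta)=L^3/6$.\qed

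\section{Proof of Theorem \ref{thm:ci}}\label{sec:ci}

Put $D=d_1\cdots d_r$. The total Chern class of a nonsingular complete intersection $X$ is $(1+\eta)^{r+3}\prod_i(1+d_i\eta)^{-1}$, where $\eta$ is the hyperplane class and $\eta^2=D$. Noether's formula $p_g+1=(c_1^2+c_2)/12$ then gives
\begin{equation}\label{pg}
p_g(X)=D\Big(\frac16\sum_id_i^2+\frac14\sum_{i<j}d_id_j\Big)+O_r\Big(D\sum_id_i\Big).
\end{equation}
We will realize the first sum by the tori of Theorem~\ref{thm:main}, and the second by products of two ovals.

For an integer $e\geq1$ set $o(e)=h(e-3)$ and $t(e)=m(e-4)$ if $e\geq4$, and $o(e)=t(e)=0$ otherwise. These numbers are nonnegative, and by \eqref{md}
\begin{equation}\label{ot}
o(e)\geq\frac{e^2}{2}-O(e),\qquad t(e)\geq\frac{e^3}{6}-O(e^2).
\end{equation}
For a form in variables $y_0,y_1,\dots$, its \emph{restriction to $[a,b]$} is obtained by setting $y_j=0$ for $j\notin[a,b]$. We regard it as an equation on the open subset of $\RP^{b-a}$ where none of $y_a,\dots,y_b$ vanishes.

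\begin{lemma}\label{lem:form}
For every $e\geq1$ there is a real form $\phi_e(y_0,y_1,y_2,y_3)$ of degree $e$ such that:
\begin{itemize}
\item[1)] its restrictions to $[0,1]$, $[1,2]$ and $[2,3]$ each have $e$ simple real zeros;
\item[2)] its restrictions to $[0,2]$ and $[1,3]$ each have $o(e)$ regular ovals;
\item[3)] its restriction to $[0,3]$ has $t(e)$ regular tori.
\end{itemize}
\end{lemma}

In homogeneous coordinates $x_0,\dots,x_{r+2}$, and for $1\leq i\leq r$, put
$$f_i(x)=\phi_{d_i}(x_{i-1},x_i,x_{i+1},x_{i+2}),\qquad f_{i,\tau}(x)=f_i\big((\tau^{-ij}x_j)_{0\leq j\leq r+2}\big).$$

Consider a sequence of integers $0=b_0<b_1<\dots<b_r=r+2$. We have $i\leq b_i\leq i+2$, so the \emph{block} $[b_{i-1},b_i]$ is contained in $[i-1,i+2]$. Either one block has length three, or two blocks have length two, and all the other blocks have length one. The sequence is determined by the indices of the long blocks, and any choice of indices occurs.

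Define $w_0=0$ and $w_j-w_{j-1}=i$ for $b_{i-1}<j\leq b_i$, and substitute $x_j=\tau^{w_j}x_j'$. In $f_{i,\tau}$ the variable $x_j'$ is then multiplied by $\tau^{w_j-ij}$. As a function of $j$, this exponent strictly decreases up to $b_{i-1}$, is constant on the $i$-th block, and strictly increases after $b_i$. Since $f_i$ is homogeneous, a suitable positive multiple of $f_{i,\tau}$ converges, as $\tau\to0$, to the restriction of $f_i$ to the $i$-th block.

Use the coordinates $z_j=x_j'/x_{j-1}'$ on the set where no $x_j'$ vanishes. After division by a monomial, the $i$-th limit equation involves only the $z_j$ with $b_{i-1}<j\leq b_i$. These groups of variables are disjoint, so the zero set of the limit system is a product. By Lemma~\ref{lem:form}, the limit system has
\begin{itemize}
\item $t(d_i)\,D/d_i$ regular tori if the $i$-th block has length three;
\item $o(d_i)\,o(d_j)\,D/(d_id_j)$ regular tori if the $i$-th and $j$-th blocks have length two.
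\end{itemize}
By Lemma~\ref{lem:persist} they give regular tori of $(f_{1,\tau},\dots,f_{r,\tau})$, on which
$$\log|x_j/x_{j-1}|=(w_j-w_{j-1})\log\tau+O(1).$$
The differences $w_j-w_{j-1}$ determine the sequence $(b_i)$, so for small $\tau$ different sequences give different tori. After a perturbation we obtain a nonsingular complete intersection with at least
$$D\Big(\sum_i\frac{t(d_i)}{d_i}+\sum_{i<j}\frac{o(d_i)\,o(d_j)}{d_id_j}\Big)$$
tori. By \eqref{ot} and \eqref{pg}, this number is at least $p_g(X)-O_r(D\max_id_i)$.

When $\max_id_i$ is large in terms of $r$, formula \eqref{pg} gives $p_g(X)\geq D(\max_id_i)^2/12$, and the theorem follows. The remaining multidegrees are finite in number, and for them the statement is trivial once $C_r$ is large enough.\qed

\section{Proofs of Lemmas}\label{sec:lemmas}

\subsection{Proof of Lemma \ref{lem:persist}}
We may work in disjoint neighbourhoods of the components, so it is enough to treat one component $\Sigma$. Let $\pi$ be a smooth retraction of a neighbourhood of $\Sigma$ onto $\Sigma$. The map $(\pi,\Phi)$ identifies an arbitrarily small compact neighbourhood of $\Sigma$ with $\Sigma\times\overline B$, where $\overline B\subset\RR^c$ is a closed ball centred at $0$. In these coordinates $\Phi(p,v)=v$.

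If $\widetilde\Phi$ is $C^1$-close to $\Phi$, then for every $p$ the map $v\mapsto v-\widetilde\Phi(p,v)$ is a contraction of $\overline B$ into $\frac12\overline B$. Hence $\widetilde\Phi(p,\cdot)$ has a unique zero $v(p)$ in $\overline B$. This zero is nondegenerate, lies in $\frac12\overline B$, and depends smoothly on $p$. The graph of $v(\cdot)$ is the required component.

\subsection{Proof of Lemma \ref{lem:elim}}
By Lemma~\ref{lem:persist}, the map
$$(p,v)\mapsto\big(R(p),\ A(p)-\varepsilon v,\ B(p,v)\big)$$
has distinct regular components near $\Sigma_1,\dots,\Sigma_q$ when $\varepsilon$ is small. Its middle coordinate is a submersion, whose zero set is the graph $v=A(p)/\varepsilon$. So these are regular components of the restriction of $(R,B)$ to the graph. The projection identifies the graph with $\RR^n$.

\subsection{Proof of Lemma \ref{lem:harnack}}
Harnack's construction (\cite{Harnack}, see also \cite{ViroSurvey}) gives a nonsingular real projective plane curve of degree $m$ with $h(m)+1$ components, one of which meets a line $\Lambda$ in $m$ distinct real points. By B\'ezout's theorem the other $h(m)$ components avoid $\Lambda$.

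To obtain $B_m$, take $\Lambda$ as the line at infinity. Choose affine coordinates in which the direction of the $x$-axis is not one of the $m$ points, and normalize the equation.

To obtain $A_m$, choose a point of $\Lambda$ that is not on the curve, and a second line through this point. If the second line is close enough to $\Lambda$, it also avoids the $h(m)$ components. Take it as the line at infinity, and choose affine coordinates with $\Lambda=\{y=0\}$.

\subsection{Proof of Lemma \ref{lem:okounkov}}
Every complex section of $L^d$ has the form $s'+is''$ with $s',s''$ real, and its smallest exponent is the smallest exponent of $s'$ or of $s''$. So $\Gamma_d$ does not change if complex sections are allowed, and $\Delta$ is the usual Okounkov body for the flag given at $o$ by $\{x_1=0\}\supset\{x_1=x_2=0\}\supset\{o\}$.

By Lazarsfeld and Musta\c{t}\u{a} \cite[Theorem A and Lemma 2.2]{LM}, it is a convex body of volume $L^3/3!$, and the semigroup $\Gamma=\{(\alpha,d):\alpha\in\Gamma_d\}$ generates $\ZZ^4$ as a group.

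We also use the approximation theorem of Kaveh and Khovanskii \cite[Theorem 1.6]{KK}. Let $\Gamma$ be a semigroup that generates $\ZZ^4$. Consider a closed strictly convex cone that lies, apart from the origin, in the interior of the closed convex cone spanned by $\Gamma$. The theorem says that all lattice points of the smaller cone that are far enough from the origin belong to $\Gamma$. Applying it to the cone over $K\times\{1\}$ gives the second statement.

\subsection{Proof of Lemma \ref{lem:transplant}}
Write $P=\sum_{\alpha\in E}p_\alpha x^\alpha$ with $E\subset\Gamma_d$. For each $\alpha\in E$ choose a real section with expansion
$$s_\alpha=x^\alpha+\sum_{\beta>\alpha}c_{\alpha\beta}\,x^\beta,$$
where $>$ is the lexicographic order. Take an integer $M$ larger than $\alpha_2+\alpha_3$ for all $\alpha\in E$, and put $w=(M^2,M,1)$. Then
$$\langle w,\beta\rangle\geq\langle w,\alpha\rangle+1\qquad\text{for all }\alpha\in E\text{ and all }\beta\in\NN^3\text{ with }\beta>\alpha.$$

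Given $\rho>0$, choose $\tau_0>0$ so small that all the series converge absolutely at $\tau_0^w(\rho,\rho,\rho)$. For $\tau\leq\tau_0$ and complex $x$ with $|x_i|\leq\rho$, we have
$$\big|\tau^{-\langle w,\alpha\rangle}s_\alpha(\tau^wx)-x^\alpha\big|\leq\frac{\tau}{\tau_0}\sum_{\beta>\alpha}|c_{\alpha\beta}|\,\tau_0^{\langle w,\beta-\alpha\rangle}\rho^{|\beta|}=O(\tau).$$
Therefore the real sections
$$s_\tau=\sum_{\alpha\in E}p_\alpha\,\tau^{-\langle w,\alpha\rangle}s_\alpha$$
satisfy $s_\tau(\tau^wx)\to P(x)$ uniformly on compact subsets of $\CC^3$. By Cauchy's estimates the convergence is also in $C^1$ on compact subsets of $\RR^3$, and Lemma~\ref{lem:persist} applies.

\subsection{Proof of Lemma \ref{lem:form}}
Let $S(a,b)=\prod_{i=1}^e(a+\mu_ib)$, where the $\mu_i$ are distinct positive numbers with product $1$. The form
$$\phi'=S(y_0,y_1)+S(y_1,y_2)+S(y_2,y_3)-y_1^e-y_2^e$$
restricts to $S$ on each of $[0,1]$, $[1,2]$ and $[2,3]$, so it satisfies 1). For $e\leq3$ there is nothing more to prove.

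Let $e\geq4$. Translating and homogenizing, we get from Lemma~\ref{lem:harnack} a ternary form $B$ of degree $e-3$ with $o(e)$ regular ovals on which all coordinates are positive. In the same way, the definition of $m(e-4)$ gives a quaternary form $P$ of degree $e-4$ with $t(e)$ regular tori on which all coordinates are positive. Put
\begin{align*}
\phi''&=\phi'+M_1\big(y_0y_1y_2\,B(y_0,y_1,y_2)+y_1y_2y_3\,B(y_1,y_2,y_3)\big),\\
\phi_e&=\phi''+M_2\,y_0y_1y_2y_3\,P(y_0,y_1,y_2,y_3).
\end{align*}
The terms added in the first line do not change the restrictions in 1), and exactly one of them survives on each of $[0,2]$ and $[1,3]$. By Lemma~\ref{lem:persist}, applied to $\phi''/M_1$, the form $\phi''$ satisfies 2) when $M_1$ is large. The term added in the second line does not change the restrictions in 1) or 2). For the same reason, $\phi_e$ satisfies 3) when $M_2$ is large.

\section{Examples}\label{sec:examples}

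\subsection{A surface of degree $100$}
The recursion \eqref{rec} gives more than the closed formula \eqref{md}. We have $a_5=39$, $a_{11}=846$, $a_{24}=11363$ and $a_{50}=114024$. Hence
$$m(10)\geq39,\quad m(22)\geq924,\quad m(48)\geq13211,\quad m(100)\geq140446.$$
So some surface of degree $100$ has at least $140446$ tori, while \eqref{arnold} allows at most $156850$. A tube \eqref{tube} around a curve of the same construction degree $k=50$ has at most $g_{50}+1=120002$ tori.

\subsection{Other ambient spaces}
For $W=(\CP^1)^3$ and $L=\mathcal O(1,1,1)$ we have $L^3=6$. By Theorem~\ref{thm:threefold}, the largest number of tori on a real surface of tridegree $(d,d,d)$ is $(1+o(1))d^3$.

For a real quadric threefold with $L=\mathcal O(1)$ the answer is $(1/3+o(1))d^3$. This holds for every real form of the quadric that has a real point, since the answer does not depend on the topology of $\RR W$.

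For the intersection of two hypersurfaces of degree $d$ in $\RP^4$, Theorem~\ref{thm:ci} and \eqref{pg} give $\frac{7}{12}d^4+O(d^3)$. Of these tori, about $d^4/3$ come from Theorem~\ref{thm:main} and about $d^4/4$ are products of ovals.

\section{Appendix: the Arnold--Kharlamov inequality}

For completeness we give the classical argument (compare \cite{Arnold,DK}).

\begin{prop}\label{prop:arnold}
Let $X$ be a connected nonsingular projective surface with a real structure $c$, and let $\beta=b_1(X;\ZZ/2)$. Then
$$\nu(X)\leq p_g(X)+1+2\beta.$$
\end{prop}

\begin{proof}
Let $\Sigma_1,\dots,\Sigma_\nu$ be the orientable components of $\RR X$ of positive genus, oriented arbitrarily. Their classes in $H_2(X;\RR)\cong H^2(X;\RR)$ are $c$-invariant and pairwise orthogonal. Multiplication by $i$ identifies the tangent and normal bundles of $\Sigma_j$ and reverses the relevant orientation, so $\Sigma_j\cdot\Sigma_j=-\chi(\Sigma_j)\geq0$. The classes therefore span a positive semidefinite subspace of the $c$-invariant part of $H^2(X;\RR)$.

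By the Hodge index theorem, a real ample class and the real part of $H^{2,0}\oplus H^{0,2}$ together span a maximal positive definite subspace. The involution $c$ preserves this subspace, changes the sign of the ample class, and exchanges $H^{2,0}$ with $H^{0,2}$. So the intersection form on the $c$-invariant part has exactly $p_g$ positive squares, and the classes $[\Sigma_j]$ span a space of dimension at most $p_g$.

It follows that the lattice
$$\mathcal R=\Big\{a\in\ZZ^\nu:\ \sum_ja_j[\Sigma_j]\text{ is torsion in }H_2(X;\ZZ)\Big\}$$
has rank at least $\nu-p_g$. It is a primitive sublattice, so its reduction modulo $2$ is a subspace of $H_2(\RR X;\ZZ/2)$ of the same dimension. The image of this subspace in $H_2(X;\ZZ/2)$ consists of reductions of torsion classes. The torsion subgroups of $H_2(X;\ZZ)$ and $H_1(X;\ZZ)$ are isomorphic, so the image has dimension at most $\beta$.

It remains to show that the kernel of $H_2(\RR X;\ZZ/2)\to H_2(X;\ZZ/2)$ has dimension at most $1+\beta$. Take coefficients in $\ZZ/2$, and write $\mathcal H_j=H_j(X/c,\RR X)$. Smith's exact sequence contains the segments
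$$\mathcal H_{j+1}\longrightarrow\mathcal H_j\oplus H_j(\RR X)\longrightarrow H_j(X),$$
where the second map is induced by the inclusion on the second summand. Taking $j=4$ gives $\dim\mathcal H_4\leq1$. Taking $j=3$ gives $\dim\mathcal H_3\leq1+b_3(X;\ZZ/2)=1+\beta$. Taking $j=2$ shows that the kernel has dimension at most $\dim\mathcal H_3$. Hence $\nu-p_g\leq\beta+(1+\beta)$.
\end{proof}

\end{document}
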